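\documentclass[12pt]{amsart}
\usepackage{a4wide,enumerate,amssymb}
\allowdisplaybreaks

\let\pa\partial
\let\na\nabla
\let\eps\varepsilon
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ii}{\mathrm{i}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Loss of continuity and uniqueness]{Loss of continuity and uniqueness
for cross-diffusion systems with two components in one space dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
It is shown that an entropy structure guarantees neither regularity nor
uniqueness for cross-diffusion systems, even for two components in one space
dimension. For every smooth entropy density with positive definite Hessian, a
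smooth, uniformly parabolic diffusion matrix with a symmetric mobility is
constructed such that a bounded solution with smooth periodic initial datum
becomes discontinuous in finite time. This solution has two different
continuations, both of which satisfy the entropy identity. The matrix can be
chosen arbitrarily close to a scalar one, relative to its size. As a
consequence, the Maxwell-Stefan equations for three species with smooth,
positive, composition-dependent friction coefficients may lose regularity and
uniqueness. The proof is based on one shrinking and two expanding self-similar
spirals with a common trace at the singular time.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the regularity and uniqueness of solutions to
cross-diffusion systems of the form
\begin{equation}\label{1.eq}
  \pa_t u = \diver(A(u)\na u), \quad t>0, \quad u(0)=u^0\quad\mbox{in }\T^d,
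\end{equation}
where $u=(u_1,u_2)$ takes values in an open set $\mathcal D\subset\R^2$,
$A:\mathcal D\to\R^{2\times2}$ is smooth, and $\T=\R/\Z$. The system has an
entropy structure if there is a convex function $h$ on $\mathcal D$ for which
$h''(u)A(u)$ is positive definite. Smooth solutions then satisfy
\begin{equation}\label{1.ei}
  \int_{\T^d}h(u(t))dx + \int_0^t\int_{\T^d}\na u:h''(u)A(u)\na u\,dxds
  = \int_{\T^d}h(u^0)dx.
\end{equation}
In thermodynamic models, the mobility $A(u)h''(u)^{-1}$ is moreover symmetric.

Identity \eqref{1.ei} is the basis of the global theory of such systems.
J\"ungel and Zamponi \cite{JuZa16} answered an existence question of
P.-L.~Lions by finding an entropy for
\begin{equation}\label{1.lions}
  \pa_t u_i=\Delta\big(a(u_1/u_2)u_i\big),\quad i=1,2.
\end{equation}
Entropies also yield global weak solutions for population models, for the
Maxwell-Stefan equations \cite{JuSt13}, and for a general class of systems
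\cite{Jue15}. Smooth data, on the other hand, generate a unique classical
solution for a short time \cite{Ama93}. Two questions lie between these
theories. Does the classical solution persist if it stays in a compact subset
of $\mathcal D$? Is the weak solution determined by its initial datum?

The known positive answers are partial or depend on the model. Bounded weak
solutions to a class of systems with entropy are H\"older continuous outside a
small closed set \cite{BRZ20}, as in the classical theory \cite{GiSt82}.
Uniqueness is known for special structures \cite{ChJu18} and in the weak-strong
sense \cite{GHJ26}. A very recent preprint \cite{SKT26} establishes global
classical solutions for the two-species Shigesada-Kawasaki-Teramoto model in
all dimensions. On the negative side, solutions to uniformly parabolic systems
may become singular in dimension $d\ge3$, by Star\'a and John \cite{StJo95},
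and in dimension $d=2$, by Mooney \cite{Moo17}. Non-uniqueness was shown in
\cite{CJSY26} for a degenerate cross-diffusion system with advection and
segregated initial data. We do not know of an earlier example in which a
bounded smooth solution to a uniformly parabolic system of the form
\eqref{1.eq} becomes discontinuous in one space dimension. Thus one could still
hope for a general theorem when $d=1$, when there are only two components, or
when cross diffusion is weak compared to the diagonal part.

We prove that both answers are negative even if all three restrictions are
imposed together, and that this happens for every entropy. A weak solution is a
function $u\in L^2_{\rm loc}([0,\infty);H^1(\T^d))^2$, with values in a compact
subset of $\mathcal D$ and
$\pa_tu\in L^2_{\rm loc}([0,\infty);H^1(\T^d)')^2$, which satisfies
\eqref{1.eq}. We identify $\R^2$ with $\C$. Matrices act on $\C$ as real-linear
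maps, and $p\cdot q=\re(p\bar q)$.

\begin{theorem}[Loss of continuity and uniqueness]\label{thm.main}
Let $d=1$, let $h\in C^\infty(\mathcal D)$ have a positive definite Hessian,
and let $u_*\in\mathcal D$, $\eps>0$. Then there exist smooth functions
$A:\mathcal D\to\R^{2\times2}$ and $a:\mathcal D\to(0,\infty)$ such that $h''A$
is symmetric and positive definite,
\begin{equation}\label{1.A}
  |A(u)-a(u)I|\le\eps a(u)\quad\mbox{in }\mathcal D,\qquad
  A(u)=I\quad\mbox{for }|u-u_*|\ge\eps,
\end{equation}
and the following holds. There are $u^0\in C^\infty(\T)^2$, $T>0$, and two
global weak solutions $u^1$, $u^2$ to \eqref{1.eq} such that
\begin{enumerate}[\rm (i)]
\item both satisfy $|u^j-u_*|\le\eps$ and the entropy identity \eqref{1.ei}
for all $t>0$;
\item both are smooth in $(\T\times[0,2T])\setminus\{(0,T)\}$, and $u^1=u^2$
for $t\le T$;
\item they are discontinuous at time $T$: for some $\mu>0$ and
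$c\in\C\setminus\{0\}$,
$$
  u^j(x,T)=u_*+c\,e^{2\ii\mu\log|x|}+o(1)\quad\mbox{as }x\to0;
$$
\item $\liminf_{t\searrow T}|u^1(0,t)-u^2(0,t)|>0$.
\end{enumerate}
\end{theorem}

Viewing $u^j$ as functions of $x_1$, we obtain counterexamples on $\T^d$ for
every $d$. The theorem is optimal in the number of components and in the
strength of the coupling. Indeed, if there is one component, or if
$A(u)=a(u)I$, bounded weak solutions are smooth by Nash's theorem \cite{Nas58}
and Schauder estimates.

The first property in \eqref{1.A} allows us to realize the example in a
standard class of physical models. The Maxwell-Stefan equations for an ideal
mixture of three species with molar fractions $c_i$ and fluxes $J_i$ are
\begin{equation}\label{1.ms}
  \pa_tc_i+\pa_xJ_i=0,\quad
  \pa_xc_i=-\sum_{j\ne i}k_{ij}(c)(c_jJ_i-c_iJ_j),\quad
  \sum_{i=1}^3c_i=1,\quad\sum_{i=1}^3J_i=0,
\end{equation}
with friction coefficients $k_{ij}=k_{ji}>0$. Solving for the fluxes turns
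\eqref{1.ms} into a system \eqref{1.eq} for $u=(c_1,c_2)$ with entropy density
$h=\sum_{i=1}^3c_i\log c_i$; see \cite{Bot11,JuSt13}.

\begin{theorem}[Maxwell-Stefan equations]\label{thm.ms}
For every $\eps>0$, there exist smooth positive functions $k_{12}$, $k_{13}$,
$k_{23}$ on the closed simplex of compositions, with
$\max_{i<j}k_{ij}(c)\le(1+\eps)\min_{i<j}k_{ij}(c)$ for all $c$, such that
\eqref{1.ms} on $\T$ has two strictly positive global weak solutions with the
same smooth initial datum. They have the properties {\rm (i)-(iv)} of Theorem
\ref{thm.main} with $u_*=(\frac13,\frac13)$.
\end{theorem}

As in \cite{Moo17,StJo95}, we choose the solution first and the coefficients
afterwards. The ansatz of a spiraling self-similar solution,
$$
  U(x,t)=|t|^{\ii\mu}F\big(x/\sqrt{|t|}\big),
$$
is taken from Mooney \cite{Moo17}. Its use in one dimension rests on a new
observation: the existence of a suitable coefficient is equivalent to a
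differential inclusion for one complex function, and the velocities in this
inclusion lie in an open convex cone. We solve it explicitly by a logarithmic
spiral followed by a straight segment. For small $\mu$, the spiral turns
slowly, and this gives \eqref{1.A}. The modulus $|F|$ is monotone in $|x|$, so
that the coefficient is a function of the solution alone.

The profile for $t<0$ satisfies $|F|>1$, which leaves the unit disc free for
the times $t>0$. There we place two profiles with the same trace at $t=0$. One
solves the heat equation. The other enters an annulus that the first one never
visits, and $A$ is modified only there. The scenario of non-uniqueness through
several expanding profiles is known from geometric flows and fluid mechanics
\cite{AIC95,JiSv15}. Finally, we pass from $\R$ to $\T$ by adjusting finitely
many modes of the initial datum, a common device in blow-up theory (see, e.g.,
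\cite{BrKu94}).

In Section \ref{sec.deriv}, we derive the differential inclusion. The profiles
and the diffusion matrix are constructed in Section \ref{sec.aux}. Theorems
\ref{thm.main} and \ref{thm.ms} are proved in Sections \ref{sec.main} and
\ref{sec.ms}, respectively.

\section{Derivation of the profile conditions}\label{sec.deriv}

Let $\mu>0$ and $0<\vartheta<1$. We treat negative and positive times together,
writing $\sigma=\operatorname{sign}t$ and $y=x/\sqrt{|t|}$. The function
$U=|t|^{\ii\mu}F(y)$ satisfies $\pa_tU=\pa_x(|t|^{\ii\mu-1/2}J(y))$ if and only if
\begin{equation}\label{2.ode}
  J'=\sigma\Big(\ii\mu F-\frac y2F'\Big).
\end{equation}
The heat equation corresponds to $J=F'$. We call a solution to
$E''=\sigma(\ii\mu E-\frac y2E')$ a {\em heat profile}. It satisfies
\begin{equation}\label{2.mod}
  \big(e^{\sigma y^2/4}(|E|^2)'\big)'=2e^{\sigma y^2/4}|E'|^2.
\end{equation}

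Let $(F,J)$ be a smooth solution to \eqref{2.ode} on $\R$, with $F$ even and
nowhere zero and $J$ odd. We set $\nu=F'/F$ and $\zeta=J/F$. The pair is called
{\em admissible} if $\nu/y$ and $\zeta/y$ are analytic functions of $y^2$ near
$y=0$ and
\begin{equation}\label{2.adm}
  \sigma\re\frac{\nu}{y}>0,\quad \frac\zeta y\ne0,\quad
  \Big|\arg\frac{\nu/y}{\zeta/y}\Big|<\vartheta\qquad\mbox{for all }y\ge0.
\end{equation}
The first condition makes $|F|$ strictly monotone on $[0,\infty)$. The last one
says that $J$ and $F'$ are almost parallel.

Equation \eqref{2.ode} is equivalent to
$\nu(\zeta+\sigma y/2)=\sigma\ii\mu-\zeta'$. For any function $g(y)\ne0$, this
relation is solved by
\begin{equation}\label{2.g}
  \zeta=\frac{\sigma y(1-g)}{2g},\quad \nu=\frac{\xi}{yg},\quad\mbox{where }
  \xi=yg'+g\Big(\frac{g}{g_0}-1\Big),\quad g_0=\frac{1}{1+2\ii\mu}.
\end{equation}
Conversely, a solution with $F\neq0$ and $\zeta+\sigma y/2\ne0$ has this form,
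with $g=(1+2\sigma\zeta/y)^{-1}$. For a heat profile $E$, we denote this
function by $g_E$. Since $\nu/\zeta=2\sigma\xi/(y^2(1-g))$, conditions
\eqref{2.adm} become $g\ne0,1$ and
\begin{equation}\label{2.inc}
  \frac{\xi}{y^2}\in\mathcal C_\sigma(g):=\Big\{z\in\C:\ \sigma\re\frac zg>0,\
  \Big|\arg\frac{\sigma z}{1-g}\Big|<\vartheta\Big\}.
\end{equation}
The set $\mathcal C_\sigma(g)$ is an open convex cone.

A {\em core} is a continuous, piecewise smooth function
$g:[0,y_0]\to\C\setminus\{0,1\}$ which is analytic in $y^2$ near $y=0$,
satisfies $g(0)=g_0$, and solves \eqref{2.inc} on all of $[0,y_0]$. At corners,
\eqref{2.inc} is required for both one-sided derivatives.

\section{Auxiliary lemmas}\label{sec.aux}

We first attach a core to a heat profile. Only the end value of the core
matters, not its length.

\begin{lemma}[Gluing]\label{lem.glue}
Let $g$ be a core on $[0,y_0]$, let $y_*>0$, and let $E$ be a heat profile with
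$\sigma(|E|^2)'>0$ on $[y_*,\infty)$ and $g_E(y_*)=g(y_0)$. Then for every
$y_1>y_*$, there is an admissible pair with $(F,J)=(E,E')$ on $[y_1,\infty)$.
\end{lemma}

\begin{proof}
Since $\mathcal C_\sigma(g)$ is a cone, $y\mapsto g(yy_0/y_*)$ is a core too, so
we may assume that $y_0=y_*$. We extend $g$ by $g_E$. For $y\ge y_*$, we have
$\nu=\zeta=E'/E$ and $\sigma\re\nu>0$. Hence $\re(1/g)>1$, and \eqref{2.inc}
holds there.

Next, we remove the finitely many corners. Near a corner, replace $g$ by
$g+\chi(g*\rho_\eta-g)$, where $\rho_\eta$ is a mollifier and $\chi$ is a
cut-off function which equals one near the corner. As $\eta\to0$, the new
function converges uniformly to $g$, and its derivative is a convex combination
of nearby values of $g'$, up to an error $o(1)$. Condition \eqref{2.inc} is open
in $(y,g,g')$ and convex in $g'$. It is therefore preserved if first the support
of $\chi$ and then $\eta$ are chosen small. We can also keep $g=g_E$ on
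$[y_1,\infty)$.

Now extend $g$ evenly, define $\nu$ and $\zeta$ by \eqref{2.g}, and set
$F(y)=E(y_1)\exp\int_{y_1}^y\nu\,ds$ and $J=\zeta F$.
\end{proof}

We say that a heat profile $E$ has {\em trace} $\alpha\in\C$ if
$|t|^{\ii\mu}E(x/\sqrt{|t|})$ extends smoothly to $\{x>0,\ \sigma t\ge0\}$, with
value $\alpha x^{2\ii\mu}$ at $t=0$. Then $|E(y)|\to|\alpha|$ as $y\to\infty$.

\begin{lemma}[Shrinking profile]\label{lem.shr}
Let $\sigma=-1$ and $0<\mu<\frac18e^{-\pi/\vartheta}$. There is an admissible
pair $(F_-,J_-)$ which, for large $y$, equals $(E,E')$ for a heat profile $E$
with trace one. In particular, $|F_-|>1$.
\end{lemma}

\begin{proof}
{\em Step 1: the heat profile.} For $x>0$ and $t\le0$, consider
$$
  \frac1{\sqrt{4\pi}}\int_\R\big(x+\ii s\sqrt{-t}\big)^{2\ii\mu}e^{-s^2/4}ds,
$$
with the principal branch of the power. An integration by parts shows that this
function solves the heat equation. All its $x$-derivatives are continuous up to
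$t=0$, so it is smooth up to $t=0$. It thus defines a nonconstant heat profile
$E$ with trace one and $E'(y)=O(1/y)$ as $y\to\infty$. As a solution to a linear
differential equation, $E$ extends smoothly to $\R$. By \eqref{2.mod},
$$
  (|E|^2)'(y)=-2e^{y^2/4}\int_y^\infty|E'|^2e^{-s^2/4}ds<0\quad\mbox{for }y\ge0.
$$
Therefore $\re(1/g_E)>1$ for $y>0$, and $g_E=(1-2E'/(yE))^{-1}\to0$ as
$y\searrow0$.

It is convenient to work with $\gamma=1-g$. The inequality $\re(1/g)>1$ means
that $\gamma$ lies in the disc $\mathcal B=\{|\gamma-\frac12|<\frac12\}$. We fix
$y_*>0$ so small that $\gamma_1:=1-g_E(y_*)\in\mathcal B$ satisfies
$|\gamma_1|>\frac12$ and $\varphi_1:=\arg\gamma_1\in(-\pi/8,\pi/8)$. The starting
point $\gamma_0:=1-g_0=2\ii\mu/(1+2\ii\mu)$ satisfies
$$
  \varphi_0:=\arg\gamma_0=\frac\pi2-\arctan(2\mu),\quad
  |\gamma_0|=\cos\varphi_0\le2\mu.
$$
By Lemma \ref{lem.glue}, it suffices to find a core ending at $1-\gamma_1$.

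{\em Step 2: a curve tangent to the cones.} We construct a piecewise analytic
curve $G(s)=1-\gamma(s)$, $0\le s\le s_2$, from $g_0$ to $1-\gamma_1$ such that
$G'(s)\in\mathcal C_{-1}(G(s))$ for all $s$. This condition reads as
\begin{equation}\label{3.cone}
  \re\big(\gamma'(1-\bar\gamma)\big)>0,\quad|\arg(\gamma'/\gamma)|<\vartheta.
\end{equation}
The first piece is the spiral
$$
  \gamma(s)=\gamma_0e^{(1-\ii\beta)s},\quad 0\le s\le
  s_1:=\log\frac{|\gamma_1|}{2|\gamma_0|},\quad
  \beta:=\frac{\varphi_0-\varphi_1}{s_1},
$$
which ends at $\gamma_1/2$. Since $s_1\ge\log(1/(8\mu))>\pi/\vartheta$, we have
$0<\beta<\vartheta$. This gives the second inequality in \eqref{3.cone}. With
$\varphi=\varphi_0-\beta s$, the first one is equivalent to
$$
  \cos\varphi+\beta\sin\varphi-|\gamma_0|e^s>0.
$$
The function $\cos\varphi+\beta\sin\varphi$ is positive on
$[\varphi_1,\varphi_0]$ and hence concave there. So the left-hand side is
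concave in $s$. It equals $\beta\sin\varphi_0>0$ at $s=0$ and is larger than
$\cos\frac\pi8-\sin\frac\pi8-\frac12>0$ at $s=s_1$. Thus it is positive on
$[0,s_1]$.

The second piece is the segment $\gamma(s)=\frac12\gamma_1e^{s-s_1}$ for
$s_1\le s\le s_2:=s_1+\log2$. It lies in $\mathcal B$ and satisfies
$\gamma'=\gamma$, so \eqref{3.cone} follows from $\re\gamma>|\gamma|^2$.

{\em Step 3: parametrization.} Let $g(y)=G(s(y))$, where $s'(y)>0$ for $y>0$
and $s(y)=y^2$ near zero. Then
$$
  \xi=ys'(y)G'(s)+G(s)\big(G(s)/g_0-1\big).
$$
The first term belongs to $\mathcal C_{-1}(G(s))$. The second one equals
$sG'(0)+O(s^2)$, so it belongs to the same cone for $0<s\le s_0$, if $s_0$ is
small. By convexity, \eqref{2.inc} holds in this range for any parametrization.
It also holds at $y=0$, where $\xi/y^2=3G'(0)$. On the compact interval
$[s_0,s_2]$, the second term is bounded, and \eqref{2.inc} holds if $ys'(y)$ is
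sufficiently large there. Choosing $s(y)$ accordingly gives the core.
\end{proof}

For $\sigma=1$, the bounded solutions to the heat equation with initial data
$|x|^{2\ii\mu}$ and $\operatorname{sign}(x)|x|^{2\ii\mu}$ define an even heat
profile $E_{\rm e}$ and an odd heat profile $E_{\rm o}$, both with trace one.
Using the heat kernel, we compute
\begin{equation}\label{3.gam}
  E_{\rm e}(0)=\frac{4^{\ii\mu}}{\sqrt\pi}\Gamma\Big(\frac12+\ii\mu\Big),\quad
  E_{\rm o}'(0)=\frac{4^{\ii\mu}}{\sqrt\pi}\Gamma(1+\ii\mu).
\end{equation}
The first expanding profile is $F_1:=E_{\rm e}$. By \eqref{2.mod},
$|F_1(0)|\le|F_1|<1$. The second one deviates from a heat profile only below
this range.

\begin{lemma}[Second expanding profile]\label{lem.exp}
Let $\sigma=1$ and $\mu>0$. There exist an admissible pair $(F_2,J_2)$, a heat
profile $E$ with trace one, and $y_2>0$ such that $(F_2,J_2)=(E,E')$ on
$[y_2,\infty)$ and $|F_2(y_2)|<|F_1(0)|$.
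\end{lemma}

\begin{proof}
Set $\kappa=E_{\rm e}(0)/E_{\rm o}'(0)$. By \eqref{3.gam},
$(\frac12+\ii\mu)\kappa=\Gamma(\frac32+\ii\mu)/\Gamma(1+\ii\mu)$. The series for
$\Gamma'/\Gamma$ shows that this number has the argument
$$
  \int_1^{3/2}\sum_{n=0}^\infty\frac{\mu}{(n+s)^2+\mu^2}\,ds
  \in\Big(0,\frac\pi4\Big].
$$
Thus $m_0:=-\ii(\frac12+\ii\mu)e^{-\ii\delta}$ satisfies $\re m_0>0$ and
$\re(m_0\kappa)>0$ for $\delta=0$. We fix $\delta\in(0,\vartheta)$ so small that
both inequalities remain true.

Let $g(y)=g_0(1+\ii e^{-\ii\delta}y^2)$. At $y=0$, we have
$$
  \frac{\xi}{y^2g}=3\ii e^{-\ii\delta},\quad
  \frac{\xi}{y^2(1-g)}=\frac{3}{2\mu}e^{-\ii\delta}.
$$
Hence $g$ is a core on $[0,y_0]$ for small $y_0>0$. Since
$m:=\frac12(1/g(y_0)-1/g_0)=m_0y_0^2+O(y_0^4)$, we can fix $y_0$ such that, in
addition, $\re m>0$ and $\re(m\kappa)>0$.

For $y_*>0$, let $\widetilde E$ be the heat profile with $\widetilde E(y_*)=1$
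and $\widetilde E'(y_*)=y_*(\ii\mu+m)$. Then $g_{\widetilde E}(y_*)=g(y_0)$.
Moreover, $(|\widetilde E|^2)'>0$ on $[y_*,\infty)$, by $\re m>0$ and
\eqref{2.mod}. As $y_*\to0$, we have $\widetilde E''=\ii\mu+O(y_*^2)$ on
$[0,y_*]$, and so
$$
  \widetilde E(0)=1+O(y_*^2),\quad \widetilde E'(0)=my_*+O(y_*^3).
$$
Writing $\widetilde E$ as a combination of $E_{\rm e}$ and $E_{\rm o}$, we find
that it has the trace
$$
  \alpha=\frac{\widetilde E(0)}{E_{\rm e}(0)}
  +\frac{\widetilde E'(0)}{E_{\rm o}'(0)}
  =\frac{1+m\kappa y_*+O(y_*^2)}{F_1(0)}.
$$
As $\re(m\kappa)>0$, we obtain $|\alpha|>1/|F_1(0)|$ for small $y_*$. Therefore
$E=\widetilde E/\alpha$ has trace one and $|E(y_*)|<|F_1(0)|$. We choose
$y_2>y_*$ with $|E(y_2)|<|F_1(0)|$ and apply Lemma \ref{lem.glue}.
\end{proof}

The three profiles combine to the functions
\begin{equation}\label{3.U}
  U^j(x,t)=\begin{cases}
  |t|^{\ii\mu}F_-\big(x/\sqrt{|t|}\big) &\mbox{for }t<0,\\
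  |x|^{2\ii\mu} &\mbox{for }t=0,\\
  t^{\ii\mu}F_j\big(x/\sqrt t\big) &\mbox{for }t>0,
  \end{cases}\qquad j=1,2.
\end{equation}
Near a point $(x,0)$ with $x\ne0$, they solve the heat equation on both sides
of $t=0$ and have the same trace, so all derivatives match. Hence $U^j$ is
smooth except at the origin. With
$$
  \lambda=e^{\pi/\mu},\quad\varrho(x,t)=(x^2+|t|)^{1/2},\quad R=|F_-(0)|+1,
$$
we have $|U^j|\le R-1$ and $U^j(\lambda x,\lambda^2t)=U^j(x,t)$. This invariance
implies that
\begin{equation}\label{3.dU}
  |\pa_xU^j|\le C\varrho^{-1},\quad|\pa_x^2U^j|+|\pa_tU^j|\le C\varrho^{-2}.
\end{equation}

\begin{lemma}[Diffusion matrix]\label{lem.A}
Let $\Lambda\ge1$ and $0<\eps\le\frac12$. Construct $U^1$, $U^2$ with a
sufficiently small $\vartheta$, depending only on $\Lambda$ and $\eps$. Let
$S(u)$, $|u|\le R$, be any smooth field of symmetric matrices with eigenvalues
in $[1/\Lambda,\Lambda]$. Then there exist smooth functions
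$A:\R^2\to\R^{2\times2}$ and $a:\R^2\to(0,\infty)$ such that $A=I$ and $a=1$
outside a compact subset of $\{|u|<R\}$, $SA$ is symmetric and positive
definite, $|A-aI|\le\eps a$, and
$$
  \pa_tU^j=\pa_x\big(A(U^j)\pa_xU^j\big)\quad\mbox{in }\R^2\setminus\{0\},\ j=1,2.
$$
\end{lemma}

\begin{proof}
Let $(F,J)$ be one of the pairs $(F_-,J_-)$, $(F_2,J_2)$, and let $y_1>0$ be such
that $J=F'$ on $[y_1,\infty)$. In the second case, we take $y_1=y_2$. The
functions $|F|$, $\nu/y$, and $\zeta/y$ depend smoothly on $r=y^2$ and extend
analytically to small negative $r$. If $r_0>0$ is small, \eqref{2.adm} holds for
$-r_0<r<y_1^2+r_0$. Since $d\log|F|/dr=\frac12\re(\nu/y)\ne0$, the equation
$|u|=|F|$ determines $r$ in this interval as a smooth function of $u$ in an open
annulus. For small $r_0$, the closure of this annulus lies in $\{1<|u|<R\}$ in
the first case and in $\{0<|u|<|F_1(0)|\}$ in the second case.

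On the annulus, we define
$$
  p(u)=\frac{\nu}{y}u,\quad a(u)=\frac{|\zeta/y|}{|\nu/y|},\quad
  q(u)=\frac{\zeta}{y}\frac{u}{a(u)}.
$$
Then $|q|=|p|\neq0$ and $|q-p|\le\vartheta|p|$. For small $\vartheta$, it follows
that $Sq\cdot p\ge|p|^2/(2\Lambda)$. We use the BFGS formula of quasi-Newton
methods,
$$
  Mz=z-\frac{Sp\cdot z}{Sp\cdot p}\,p+\frac{Sq\cdot z}{Sq\cdot p}\,q,\quad z\in\R^2.
$$
It gives $Mp=q$ and $|M-I|\le C(\Lambda)\vartheta$, and $SM$ is symmetric. Thus
$SM$ is positive definite and $|M-I|\le\eps$ for small $\vartheta$. For
$r\ge y_1^2$, we have $a=1$ and $M=I$. At the other boundary of the annulus, we
replace $a$ by $\chi a+1-\chi$ and $M$ by $\chi M+(1-\chi)I$. Here
$\chi(r)\in[0,1]$ is smooth, equals one for $r\ge0$, and vanishes near $-r_0$.
Outside the two annuli, we set $a=1$ and $M=I$. Then $A=aM$ has the stated
algebraic properties.

Consider $U=|t|^{\ii\mu}F(y)$. For $|y|\le y_1$, we have
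$\pa_xU=|t|^{-1/2}y\,p(U)$ and therefore
$$
  A(U)\pa_xU=|t|^{-1/2}y\,a(U)q(U)=|t|^{\ii\mu-1/2}J(y).
$$
For $|y|>y_1$, the modulus $|U|$ lies between $|F(y_1)|$ and one. There $A=I$ and
$J=F'$, so the outer terms agree again. The equation now follows from
\eqref{2.ode}. Finally, $F_1$ is a heat profile, and $A=I$ on
$\{|F_1(0)|\le|u|\le1\}$.
\end{proof}

This already gives the counterexample on the real line. To make it periodic, we
need a fact about linear systems. Let
$$
  X=L^2(\R,e^{-|x|}dx)^2,\quad\Sigma=\R\times(-1,-\lambda^{-2}),\quad
  \|v\|_\Sigma=\|v\|_{L^2(-1,-\lambda^{-2};X)}.
$$
Let $B$, $b$ be measurable matrix fields on $\Sigma$ with
\begin{equation}\label{3.ell}
  |B|+|b|\le C_1,\quad Bz\cdot z\ge|z|^2/C_1\quad\mbox{for }z\in\R^2.
\end{equation}
For $\phi\in X$ and $\|f\|_\Sigma<\infty$, the problem
$\pa_tv=\pa_x(B\pa_xv+bv)+f$, $v(-1)=\phi$, has a unique weak solution with
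$\|v\|_\Sigma+\|\pa_xv\|_\Sigma<\infty$. The test function $ve^{-|x|}$ gives
\begin{equation}\label{3.en}
  \sup_t\|v(t)\|_X+\|\pa_xv\|_\Sigma\le C\big(\|\phi\|_X+\|f\|_\Sigma\big).
\end{equation}
For $f=0$, we define $L[B,b]\phi=v(\cdot/\lambda,-\lambda^{-2})$.

\begin{lemma}[Rescaled evolution operator]\label{lem.L}
The operator $L[B,b]$ is compact on $X$. If $(B_n,b_n)$ satisfy \eqref{3.ell} and
converge to $(B,b)$ in $L^2_{\rm loc}(\Sigma)$, then $L[B_n,b_n]\to L[B,b]$ in
the operator norm.
\end{lemma}

\begin{proof}
Both claims follow if $\phi_n\rightharpoonup\phi$ weakly in $X$ implies that
$L[B_n,b_n]\phi_n\to L[B,b]\phi$ strongly. Let $v_n$ and $v$ be the corresponding
solutions. By \eqref{3.en}, the Aubin-Lions lemma, and uniqueness, $v_n\to v$ in
$L^2$ on bounded subsets of $\Sigma$. The difference $w_n=v_n-v$ solves
$$
  \pa_tw_n=\pa_x(B_n\pa_xw_n+b_nw_n+e_n),\quad e_n=(B_n-B)\pa_xv+(b_n-b)v,
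$$
and $\|e_n\|_\Sigma\to0$ by dominated convergence. We test this equation with
$\chi^2w_n$, where the cut-off function $\chi$ has bounded support and vanishes
at $t=-1$. This shows that $w_n(-\lambda^{-2})\to0$ in $L^2_{\rm loc}(\R)$. The
tails are uniformly small because of the dilation:
$$
  \int_{\{|x|>r\}}|w(x/\lambda)|^2e^{-|x|}dx
  \le\lambda e^{-(1-1/\lambda)r}\|w\|_X^2\quad\mbox{for }w\in X,\ r\ge0.
$$
This proves the strong convergence.
\end{proof}

\section{Proof of Theorem \ref{thm.main}}\label{sec.main}

We may assume that $\eps\le\frac12$ and that the disc $\{|u-u_*|\le\eps\}$ lies in
$\mathcal D$. Choose $\Lambda$ such that the eigenvalues of $h''$ on this disc
belong to $[1/\Lambda,\Lambda]$. This fixes $\vartheta$, $\mu$, $U^j$, and $R$. We
apply Lemma \ref{lem.A} with $S(u)=h''(u_*+\eps u/R)$. Until the last step, $A$
denotes the resulting matrix on $\R^2$. It is bounded with all its derivatives,
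and $A(u)z\cdot z\ge\frac12(\min a)|z|^2$.

We work on the torus $\T_\ell=\R/\ell\Z$, identified with $[-\ell/2,\ell/2]$, for
large $\ell$. Functions on $\T_\ell$ are also viewed as periodic functions on $\R$.
Constants $C$ are independent of $\ell$, and $\delta_\ell$ denotes quantities which
tend to zero as $\ell\to\infty$.

{\em Step 1: a weighted estimate.} Let $\chi$ be smooth, with $0\le\chi\le1$,
$\chi=1$ on $[-\frac18,\frac18]$, and support in $[-\frac14,\frac14]$. We set
$V^j=\chi(x/\ell)U^j$ on $\T_\ell$ and omit the index $j$ when it plays no role.
By \eqref{3.dU}, the residual $f=\pa_x(A(V)\pa_xV)-\pa_tV$ satisfies
$|f|\le C\ell^{-2}$, and it vanishes for $|x|\le\ell/8$. No term arises at the
origin, since $V$ is bounded and $\varrho^{-2}$ is locally integrable in $(x,t)$.
The function $u=V+v$ solves \eqref{1.eq} if and only if
\begin{equation}\label{4.lin}
  \pa_tv=\pa_x(B_z\pa_xv+b_zv)+f
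\end{equation}
holds with $z=v$, where
$$
  B_z=A(V+z),\quad b_zv=\int_0^1\big(A'(V+sz)v\big)\pa_xV\,ds.
$$
For every $z$, the matrix $B_z$ is uniformly bounded and positive definite, and
$|b_z|\le C/\varrho$ on $\T_\ell\times[-1,1]$.

Consider a weak solution to \eqref{4.lin} on a subinterval of $[-1,0)$ or $(0,1]$.
For a positive Lipschitz weight $\omega$, the test function $\omega v$ and Young's
inequality give
$$
  \frac{d}{dt}\int_{\T_\ell}|v|^2\omega\,dx\le\int_{\T_\ell}|v|^2(W+\omega)dx
  +\int_{\T_\ell}|f|^2\omega\,dx,\quad
  W=\pa_t\omega+C_0\frac{|\pa_x\omega|^2}{\omega}+C_0\frac{\omega}{\varrho^2},
$$
where $C_0\ge1$ does not depend on $z$, $\ell$, or $\omega$. We choose
$$
  \omega=1+w^{-N},\quad w=\max\{x^2+Kt,\,K|t|\},\quad N=4C_0,\quad K=16C_0N.
$$
The function $w$ is comparable to $\varrho^2$. Outside the paraboloid
$\mathcal P=\{t<0,\ x^2<2K|t|\}$, we have $w=x^2+Kt$ and $x^2/2\le w\le K\varrho^2$.
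Using $w^{-1}\le1+w^{-N-1}$, we find there that
$$
  W\le(-NK+8C_0N^2+2C_0K)w^{-N-1}+C_0K=C_0K.
$$
In $\mathcal P$, it holds that $W\le C|t|^{-N-1}$. Consequently,
\begin{equation}\label{4.w}
  \frac{d}{dt}\int_{\T_\ell}|v|^2\omega\,dx\le C\int_{\T_\ell}|v|^2\omega\,dx
  +C|t|^{-N-1}\int_{\T_\ell}\mathbf 1_{\mathcal P}|v|^2dx+C\ell^{-3}.
\end{equation}

{\em Step 2: the linear problem for $t<0$.} For $k\ge0$, we set
$v^{(k)}(x,t)=v(\lambda^{-k}x,\lambda^{-2k}t)$ on $\Sigma$. If $v$ solves
\eqref{4.lin}, then $v^{(k)}$ solves the system with coefficients $B_z^{(k)}$,
$\lambda^{-k}b_z^{(k)}$ and source $\lambda^{-2k}f^{(k)}$. These coefficients satisfy
\eqref{3.ell} uniformly in $k$, $z$, and $\ell$, and
\begin{equation}\label{4.f}
  \|f^{(k)}\|_\Sigma\le C\exp(-\ell\lambda^k/16).
\end{equation}

Let $L$ be the operator of Lemma \ref{lem.L} for $B=A(U)$ and
$bv=(A'(U)v)\pa_xU$. Since $L$ is compact, there is $0<\theta\le\lambda^{-N}$ such
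that the circle of radius $\theta$ does not meet its spectrum. The spectral
projection $P$ for the exterior of this circle has finite rank. By density, there
is a subspace $Y\subset C_0^\infty(\R)^2$ such that $P:Y\to PX$ is bijective. Let
$\mathcal S$ be the space of sequences $(v_k)_{k\ge0}$ in $X$ with finite norm
$\sup_k\theta^{-k}\|v_k\|_X$. For $(\psi_k)\in\mathcal S$, the recursion
\begin{equation}\label{4.rec}
  v_{k+1}=L_kv_k+\psi_k,\quad v_0\in Y,
\end{equation}
with $L_k=L$ has exactly one solution in $\mathcal S$, and its norm is at most
$C\|(\psi_k)\|_{\mathcal S}$. Indeed, we must have
$Pv_k=-\sum_{n\ge k}(L|_{PX})^{k-n-1}P\psi_n$. This determines $v_0\in Y$, and
$(I-P)v_k$ is then found by forward iteration. Both expressions are bounded by
geometric series. By a Neumann series, there is $\eta>0$ such that the same
statement holds whenever $\|L_k-L\|\le\eta$ for all $k$. Here $L_0$ needs to be
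defined on $Y$ only.

For $\delta>0$, consider the closed convex set
$$
  \mathcal M=\big\{z\in L^2_{\rm loc}([-1,0);L^2(\T_\ell))^2:\
  \|z^{(k)}\|_\Sigma\le\delta\mbox{ for all }k\ge0\big\}.
$$
Given $z\in\mathcal M$ and $\phi\in Y$, let $v$ solve \eqref{4.lin} on
$\T_\ell\times(-1,0)$ with
$v(-1)=\Pi_\ell\phi:=\sum_{n\in\Z}\phi(\cdot+n\ell)$. The sequence $v_0=\phi$,
$v_k=v^{(k)}(-1)$ for $k\ge1$, satisfies \eqref{4.rec} with
$$
  L_0=L[B_z,b_z]\Pi_\ell,\quad
  L_k=L\big[B_z^{(k)},\lambda^{-k}b_z^{(k)}\big]\quad\mbox{for }k\ge1.
$$
The terms $\psi_k$ do not depend on $\phi$, and
$\|(\psi_k)\|_{\mathcal S}\le\delta_\ell$ by \eqref{3.en} and \eqref{4.f}. We have
$V^{(k)}=U$ for $|x|\le\ell/8$ and $\|\Pi_\ell\phi-\phi\|_X\le\delta_\ell\|\phi\|_X$ on
$Y$. Hence, by Lemma \ref{lem.L}, we can fix $\delta>0$ such that
$\|L_k-L\|\le\eta$ for all $k$, all $z\in\mathcal M$, and all large $\ell$. It follows
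that there is exactly one $\phi\in Y$ for which $(v_k)\in\mathcal S$. We denote the
corresponding solution by $v=\mathcal T(z)$. By \eqref{3.en} and \eqref{4.f},
\begin{equation}\label{4.dec}
  \|v_k\|_X+\|v^{(k)}\|_\Sigma\le\delta_\ell\theta^k\quad\mbox{for all }k\ge0.
\end{equation}

{\em Step 3: the nonlinear problem for $t<0$.} For large $\ell$, \eqref{4.dec}
shows that $\mathcal T$ maps $\mathcal M$ into itself. Its range is relatively
compact, by the energy estimate and the Aubin-Lions lemma on each interval
$[-1,-\lambda^{-2k}]$. If $z_n\to z$, every limit point of $(\mathcal T(z_n))$ solves
\eqref{4.lin} with an initial datum in $\Pi_\ell Y$ and satisfies \eqref{4.dec}. It
therefore equals $\mathcal T(z)$, and $\mathcal T$ is continuous. The
Schauder-Tychonoff theorem provides a fixed point $v$. Then $u=V+v$ solves
\eqref{1.eq} on $\T_\ell\times(-1,0)$. Testing with $u$, we see that
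$u\in L^2(-1,0;H^1(\T_\ell))$ and $\pa_tu\in L^2(-1,0;H^1(\T_\ell)')$. In particular,
$u(0)\in L^2(\T_\ell)$ is well defined.

By \eqref{4.dec} and $\theta\le\lambda^{-N}$,
$$
  \int_{-1}^0|t|^{-N-1}\int_{\T_\ell}\mathbf 1_{\mathcal P}|v|^2dxdt
  \le C\sum_{k=0}^\infty\lambda^{(2N-1)k}\|v^{(k)}\|_\Sigma^2\le\delta_\ell.
$$
Moreover, $\|v(-1)\|_{L^\infty}+\|v(-1)\|_{L^2(\T_\ell)}\le\delta_\ell$, since $Y$ has
finite dimension. Thus \eqref{4.w}, Gronwall's lemma, and Fatou's lemma (for
$t=0$) yield
\begin{equation}\label{4.est}
  \int_{\T_\ell}|v(t)|^2\omega(t)dx\le\delta_\ell
\end{equation}
for $-1\le t\le0$.

{\em Step 4: two continuations.} Let $j\in\{1,2\}$ and $0<s<1$. Since $A$ is
bounded and uniformly positive definite, the Galerkin method gives a weak solution
$u^{j,s}$ on $\T_\ell\times(s,\infty)$ with $u^{j,s}(s)=V^j(s)+v(0)$. The difference
$u^{j,s}-V^j$ solves \eqref{4.lin}. For $t>0$, the term with $\mathcal P$ is absent
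from \eqref{4.w}, and $\omega(s)\le\omega(0)$. So this difference satisfies
\eqref{4.est} for $s\le t\le1$, uniformly in $s$.

As $s\to0$, the initial data converge to $u(0)$ in $L^2(\T_\ell)$. By the energy
estimate and the Aubin-Lions lemma, a subsequence of $u^{j,s}(\cdot+s)$ converges,
strongly in $L^2$ and weakly in $L^2(H^1)$ on bounded time intervals, to a weak
solution $u^j$ with initial value $u(0)$. We extend it by $u$ for $t\le0$. Then $u^j$
solves \eqref{1.eq} weakly on $\T_\ell\times(-1,\infty)$, and $v=u^j-V^j$ satisfies
\eqref{4.est} for a.e.\ $t\in(-1,1)$.

For large $\ell$, we have $|u(-1)|\le R$. The function $\Psi(u)=(|u|-R)_+^2$ is
convex, its gradient is Lipschitz continuous, and $A=I$ on its support. The test
function $\Psi'(u^j)$ therefore shows that $|u^j|\le R$ for all times.

{\em Step 5: regularity away from the origin.} We use the small-oscillation
criterion behind the partial regularity theorem of Giaquinta and Struwe
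\cite[Section~3]{GiSt82}. Let $A$ be bounded, uniformly continuous, and uniformly
positive definite, and let $Q_r=(x_0-r,x_0+r)\times(t_0-r^2,t_0)$. There is
$\eps_0>0$ with the following property: if a weak solution in $Q_r$ satisfies
$|Q_r|^{-1}\int_{Q_r}|u-\bar u|^2dxdt\le\eps_0$ for some constant $\bar u$, then it is
H\"older continuous in $Q_{r/2}$, with a scale-invariant bound. For smooth $A$, it is
then smooth by Schauder estimates.

Let $(x_0,t_0)\ne0$ with $|t_0|\le\frac34$. Set $\varrho_0=\min\{\varrho(x_0,t_0),1\}$ and
$r=\tau\varrho_0$, where $0<\tau\le\frac14$. On $Q_r$, the oscillation of $V^j$ is at most
$C\tau$, by \eqref{3.dU}, and $\omega\ge\varrho_0^{-2N}/C$. Hence \eqref{4.est} gives
\begin{equation}\label{4.loc}
  \frac1{|Q_r|}\int_{Q_r}|u^j-V^j|^2dxdt\le\frac{\delta_\ell}{\tau}\varrho_0^{2N-1}.
\end{equation}
We fix first $\tau$ small and then $\ell$ large. The criterion then applies in all these
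cylinders, and $u^j$ is smooth in $(\T_\ell\times[-\frac12,\frac12])\setminus\{0\}$. The
right-hand side of \eqref{4.loc} tends to zero with $\varrho_0$. Together with the
scale-invariant H\"older bound, this shows that
\begin{equation}\label{4.lim}
  u^j(x,t)-U^j(x,t)\to0\quad\mbox{as }(x,t)\to0.
\end{equation}

{\em Step 6: conclusion.} By \eqref{3.U} and \eqref{4.lim}, we have
$u^j(x,0)=|x|^{2\ii\mu}+o(1)$ as $x\to0$, and $|u^j(0,t)|\to|F_j(0)|$ as $t\searrow0$.
Lemma \ref{lem.exp} gives $|F_2(0)|<|F_1(0)|$. The functions
$$
  u_*+\frac\eps R\,u^j\Big(\ell x,\ell^2t-\frac12\Big),\quad x\in\T,\ t\ge0,
$$
solve \eqref{1.eq} with the matrix $A(R(u-u_*)/\eps)$. By the choice of $S$, this matrix
has all the properties stated in the theorem. Statements (ii)-(iv) hold with
$T=1/(2\ell^2)$. The solutions take values in the disc $\{|u-u_*|\le\eps\}$, on which
$h$ is smooth. So the gradient of $h$, evaluated at either solution, is a valid test
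function, and \eqref{1.ei} follows from the chain rule. This proves (i).
\qed

\begin{remark}[Prescribed systems]\rm
Let $A_0$ be any smooth matrix for which $h''A_0$ is positive definite, for instance
the matrix of \eqref{1.lions} with the entropy of \cite{JuZa16}. The solutions above
never leave the disc $\{|u-u_*|\le\eps\}$. We may therefore pass from $I$ to $A_0$ by a
convex combination in the annulus $\{\eps<|u-u_*|<2\eps\}$. Thus every such system can
be changed in an arbitrarily small neighborhood of one state, keeping its entropy, so
that regularity and uniqueness fail.
\qed
\end{remark}

\begin{remark}[Linear equations]\rm
For $t<0$, the function $U^1$ solves the scalar equation $\pa_tU=\pa_x(b\,\pa_xU)$ with
the complex coefficient $b=(\zeta/\nu)(x/\sqrt{-t})$. The modulus of $b$ is bounded above
and below by positive constants, and $|\arg b|<\vartheta$. Hence Nash's theorem fails for
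complex coefficients in one space dimension, however narrow the sector containing them is.
\qed
\end{remark}

\section{Proof of Theorem \ref{thm.ms}}\label{sec.ms}

We identify $\R^2$ with the plane $Z=\{z\in\R^3:z_1+z_2+z_3=0\}$. For a positive
composition $c$, the Hessian of $h=\sum_ic_i\log c_i$ is the inner product
$\langle z,z'\rangle=\sum_iz_iz_i'/c_i$ on $Z$. For $i<j$, we introduce the symmetric
bilinear forms
$$
  e_{ij}(z,z')=c_ic_j\Big(\frac{z_i}{c_i}-\frac{z_j}{c_j}\Big)
  \Big(\frac{z_i'}{c_i}-\frac{z_j'}{c_j}\Big).
$$
They are positive multiples of the squares of three pairwise independent linear forms
on $Z$. Hence they form a basis of the three-dimensional space of symmetric bilinear
forms on $Z$. Expanding the products shows that
$\sum_{i<j}e_{ij}=\langle\cdot,\cdot\rangle$.

Both sides of the second equation in \eqref{1.ms} are vectors in $Z$. Taking the inner
product with $z\in Z$, we see that this equation is equivalent to
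\begin{equation}\label{5.weak}
  \langle\pa_xc,z\rangle=-\sum_{i<j}k_{ij}(c)e_{ij}(J,z)\quad\mbox{for all }z\in Z.
\end{equation}
We apply Theorem \ref{thm.main} to $h$, with $u_*=(\frac13,\frac13)$ and a small number
$\eps'\le\eps$ in place of $\eps$. Since $h''A$ is symmetric, so is the form
$\langle A^{-1}\cdot,\cdot\rangle$. There are therefore unique smooth functions $k_{ij}(c)$
such that
$$
  \langle A^{-1}\cdot,\cdot\rangle=\sum_{i<j}k_{ij}(c)e_{ij}.
$$
With these coefficients, \eqref{5.weak} says exactly that $J=-A\pa_xc$. Thus
\eqref{1.ms} coincides with \eqref{1.eq}.

For $|u-u_*|\ge\eps'$, we have $A=I$ and $k_{ij}=1$, so $k_{ij}$ extends smoothly to the
closed simplex. For $|u-u_*|\le\eps'$, \eqref{1.A} gives $|aA^{-1}-I|\le2\eps'$. The basis
$(e_{ij})$ depends continuously on $c$, and we infer that $|ak_{ij}-1|\le C\eps'$, where
$C$ is independent of small $\eps'$. Hence, if $\eps'$ is small enough, the coefficients
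are positive and their quotients are at most $1+\eps$. The two solutions from Theorem
\ref{thm.main} have the asserted properties.
\qed

\begin{remark}[Scope of the results]\rm
The coefficients in both theorems are constructed together with the solutions. They
depend on $\eps$, and the quotient $\max a/\min a$ is not close to one. Our results do not
decide the regularity problem for the Maxwell-Stefan equations with constant friction
coefficients, nor for two-component systems with a Laplacian structure such as
\eqref{1.lions}. They show that a proof of regularity or uniqueness for these models has
to use more than the entropy, the symmetry of the mobility, and $L^\infty$ bounds. We also
do not know whether the singularity occurs for an open set of initial data.
\qed
\end{remark}

\end{document}
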